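# Weak amenability of graph products, relatively hyperbolic groups and mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that free products and finite graph products of weakly amenable groups are weakly amenable, and we compute their Cowling–Haagerup constants. We then prove weak amenability for finitely generated groups hyperbolic relative to weakly amenable subgroups, and for mapping class groups of orientable surfaces of finite type, including all braid groups. As a consequence, every free ergodic probability measure preserving action of a non-exceptional mapping class group is virtually W\*-superrigid.

## 1. Introduction

A discrete group $G$ is *weakly amenable* if finitely supported functions on $G$, uniformly bounded in the Herz–Schur norm, converge pointwise to $1$. The infimum of the possible bounds is the *Cowling–Haagerup constant* $\Lambda(G)$. It does not increase on passing to subgroups, and $\Lambda(G\times H)=\Lambda(G)\Lambda(H)$ [CH]. See [V2] for a survey.

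Antolín and Dreesen [AD] proved that graph products preserve the Haagerup property. For weak amenability, the corresponding question is a long-standing problem even for free products; it is recorded as open in [DG]. The best previous results are the following.

- Free products of amenable groups have $\Lambda=1$ (Bożejko–Picardello [BP]).
- The condition $\Lambda=1$ is preserved by free products (Ricard–Xu [RX]) and by graph products (Reckwerdt [Re]).
- Hyperbolic groups are weakly amenable (Ozawa [Oz]). So are groups hyperbolic relative to subgroups of polynomial growth (Guentner–Reckwerdt–Tessera [GRT]), and free products of a hyperbolic group with an amenable group (Vergara [V1]).

We prove three theorems.

**Theorem A.** *If $G$ is the graph product of groups $G_v$ over a simplicial graph $\Gamma$, then*
$$\Lambda(G)=\sup\Big\{\prod_{v\in K}\Lambda(G_v): K\text{ a finite clique of }\Gamma\Big\}.$$
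*In particular, $\Lambda(G_1*G_2)=\max\{\Lambda(G_1),\Lambda(G_2)\}$.*

**Theorem B.** *A finitely generated group that is hyperbolic relative to subgroups $H_1,\dots,H_n$ is weakly amenable if and only if all the $H_i$ are.*

**Theorem C.** *The mapping class group of every connected orientable surface of finite type, possibly with boundary, is weakly amenable. In particular, all braid groups are weakly amenable.*

**Corollary D.** *Let $S$ have genus $g$, $n$ punctures and no boundary, with $3g-3+n\ge2$, and let $G=\operatorname{Mod}(S)$. Then $LG$ has no Cartan subalgebra. For every free ergodic probability measure preserving action $G\curvearrowright X$, the factor $L^\infty(X)\rtimes G$ has a unique Cartan subalgebra up to unitary conjugacy. Any free ergodic probability measure preserving action of a countable group with an isomorphic crossed product is virtually conjugate to $G\curvearrowright X$.*

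*Proof.* The group $G$ is properly proximal [HHL, Theorem 7]. The first two assertions hold for every properly proximal weakly amenable group [BIP, Theorem 1.5]. By uniqueness of the Cartan subalgebra, an isomorphism of crossed products gives an orbit equivalence. For these groups, orbit equivalence implies virtual conjugacy [Ki]. ∎

Such rigidity was known for central quotients of braid groups and related groups [CIK], and within the class of weakly compact actions [HHL].

**Method.** All three proofs average cutoffs at many widely separated scales. At a single scale, the cutoff is well behaved outside a set of bad points, and each point is bad at only boundedly many scales. Theorem C also uses a result of independent interest: the indicator function of any finite product of subsurface subgroups is a Herz–Schur multiplier (Theorem 7.2).

The walls in §3 are those of [AD]. The telescoping in §5 follows [BP] and [Oz]. In §7, the filtration by complexity is as in [BHS], the propagation of Behrstock's inequality along a word is as in [CLM], and similar words in subsurfaces appear in [DKN].

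## 2. Schur multipliers

The *Schur norm* $\|k\|\in[0,\infty]$ of a kernel $k:X\times X'\to\mathbb C$ is the least value of $\sup\|\xi(x)\|\sup\|\eta(y)\|$ over Hilbert space factorizations $k(x,y)=\langle\xi(x),\eta(y)\rangle$. The Herz–Schur norm of $\varphi:G\to\mathbb C$ is the Schur norm of $\varphi(x^{-1}y)$. We identify functions on $G$ with invariant kernels. For $\Omega\subset X\times X'$, let $\|k\|_\Omega$ be the infimum of the norms of the kernels that agree with $k$ on $\Omega$.

We use the following standard facts [BO, Appendix D]. The norm is submultiplicative, dominates the supremum norm, and is the supremum of the norms of the finite restrictions. It does not increase under pullback by maps in each variable. A function of one variable has its supremum norm, and $\|1_{\{f(x)=g(y)\}}\|\le1$.

If $k_n$ is supported on $X_n\times X_n'$, taking direct sums of factorizations gives
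$$\Big\|\sum_n k_n\Big\|^2\le\Big(\sup_x\sum_{n:\,x\in X_n}\|k_n\|\Big)\Big(\sup_y\sum_{n:\,y\in X'_n}\|k_n\|\Big).\tag{2.1}$$
In particular, the norm of a block diagonal kernel is the supremum of the norms of its blocks.

If $\Lambda(G)<C$ and $F\subset G$ is finite, there is a finitely supported $\varphi$ with $\|\varphi\|\le C$ and $\varphi=1$ on $F$: correct an approximation by small multiples of point masses. We may take $\varphi$ real and symmetric.

**Lemma 2.1 (averaging).** *Let $\Omega\subset X\times X$, and let $X_1,\dots,X_L\subset X$ be sets such that each point lies in at most $M$ of them. If $\|k_n\|_\Omega\le D$ and $\|k_n\|_{\Omega\cap(X\setminus X_n)^2}\le C$ for all $n$, then*
$$\Big\|\frac1L\sum_n k_n\Big\|_\Omega\le C+2D\sqrt{M/L}.$$

*Proof.* Extend $k_n$ separately on $(X\setminus X_n)^2$, on $X_n\times X$ and on $(X\setminus X_n)\times X_n$. Apply (2.1) to each of the last two families. ∎

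### Tame relations

A relation is *tame* if its indicator function has finite Schur norm. Tame relations are closed under finite Boolean operations and pullbacks.

A function $\varepsilon(x,y)$ is *controlled* on $\Omega$ if its value there is determined by the truth values of finitely many tame relations. For a family of functions, this will always mean that the number and the norms of these relations are uniformly bounded. Splitting $\Omega$ according to the truth values gives
$$\|F(x,\varepsilon(x,y))\|_\Omega=O(\sup|F|)\tag{2.2}$$
for every function $F$, with a constant depending only on those bounds.

Fix an even smooth function $u:\mathbb R\to[0,1]$ equal to $1$ on $[-2,2]$ and to $0$ outside $(-3,3)$. Put $u_R(t)=u(t/R)$. Fourier inversion gives, for all real functions $f,g$,
$$\|u_R(f(x)+g(y))\|\le C_u.\tag{2.3}$$
If $\varepsilon$ is real, bounded and controlled on $\Omega$, then, uniformly in $f$ and $g$,
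$$\|u_R(f(x)+g(y)+\varepsilon(x,y))-u_R(f(x)+g(y))\|_\Omega=O(1/R).\tag{2.4}$$
Indeed, splitting reduces this to constant $\varepsilon$, where it follows from Fourier inversion and $|e^{is\varepsilon/R}-1|\le|s\varepsilon|/R$.

### Localization

A pseudometric $d$ *localizes* if there is a constant $c$ with the following property. For every $r$ there is $s$ such that every kernel supported on $\{d\le r\}$ satisfies
$$\|k\|\le c\sup_{\operatorname{diam}B\le s}\|k\|_{B\times B}.$$
This property passes to subsets, with the same constants.

**Lemma 2.2.** *A pseudometric of finite asymptotic dimension localizes.*

*Proof.* Let the dimension be $n$. Choose a uniformly bounded partition $(X_i)$ such that each $r$-ball meets at most $n+1$ members. Then $k$ is the sum of its restrictions to $X_i\times N(X_i,r)$, where $N(\cdot,r)$ denotes the closed $r$-neighbourhood. By (2.1), $c=\sqrt{n+1}$ works. ∎

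## 3. Graph products

For $C\ge1$, call $\varphi:H\to\mathbb C$ *$C$-admissible* if $\varphi(e)=1$, $\varphi(a^{-1})=\varphi(a)$, $|\varphi|\le1$, and there is a factorization
$$\varphi(a^{-1}b)-\varphi(a)\varphi(b)=\langle\xi(a),\eta(b)\rangle,\qquad\|\xi(a)\|^2,\ \|\eta(a)\|^2\le C(1-|\varphi(a)|^2).$$

**Lemma 3.1.** *Let $\Lambda(H)<C$, let $F\subset H$ be finite, and let $0<\epsilon<1$. There is a finitely supported $C$-admissible $\varphi$ with $|\varphi-1|\le\epsilon$ on $F$.*

*Proof.* Fix $C'$ with $\Lambda(H)<C'<C$. Inductively choose finite symmetric sets $F_n$ and real symmetric finitely supported functions $\varphi_n$, for $n\ge1$, such that
$$F\cup\{e\}\subset F_1,\qquad\|\varphi_n\|\le C',\qquad\varphi_n=1\text{ on }F_nF_n,\qquad F_n\operatorname{supp}\varphi_n\subset F_{n+1}.$$
Put $F_0=\{e\}$ and $\varphi_0=\delta_e$. Let $\mathbb E$ be the average with weight $\epsilon$ at $n=0$ and weight $(1-\epsilon)/L$ at each of $n=1,\dots,L$. Set $\varphi=\mathbb E\varphi_n$ and $\alpha=\mathbb E1_{F_n}$. Then $\varphi(e)=1$, $|\varphi-1|\le\epsilon$ on $F$, and $|\varphi-\alpha|\le C'/L$.

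Write
$$\varphi_n(a^{-1}b)=1_{F_n}(a)1_{F_n}(b)+k_n(a,b)+r_n(a,b),$$
where $k_n$ is the restriction to $F_n^c\times F_n^c$. Then $r_0=0$, and $r_n$ is supported on $F_n\times(F_{n+1}\setminus F_n)$ and its transpose. By (2.1), $\|\mathbb Er_n\|\le2C'/\sqrt L$.

The covariance kernel $\mathbb E[1_{F_n}(a)1_{F_n}(b)]-\alpha(a)\alpha(b)$ is positive definite, with diagonal $\alpha(1-\alpha)$. The kernel $\mathbb Ek_n$ factors through vectors whose squared norms at $a$ are at most $C'(1-\alpha(a))$. Hence $\varphi(a^{-1}b)-\varphi(a)\varphi(b)$ factors through vectors whose squared norms at $a$ are at most
$$(\alpha(a)+C')(1-\alpha(a))+o(1)\le C'(1-\varphi(a)^2)+o(1),$$
uniformly in $a$ as $L\to\infty$.

For $a\ne e$ we have $0\le\alpha(a)\le1-\epsilon$. So for large $L$ we have $|\varphi(a)|<1$, and the last bound is at most $C(1-\varphi(a)^2)$. The kernel vanishes when $a=e$ or $b=e$, so we may redefine $\xi(e)=\eta(e)=0$. ∎

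Let $G$ be a graph product over a finite graph. By the normal form theorem [Gr], two reduced words for an element differ by swaps of consecutive letters from adjacent vertex groups. Write $|g|$ for their common length, and $G_{\operatorname{st}(v)}$ for the subgroup generated by $G_v$ and the adjacent vertex groups.

**Lemma 3.2.** *Let $\varphi_v$ be $C_v$-admissible on $G_v$. For a reduced word with $g_i\in G_{v_i}$, put $\Phi(g_1\cdots g_n)=\prod_i\varphi_{v_i}(g_i)$. Then $\|\Phi\|\le C_*:=\max_K\prod_{v\in K}C_v$, where $K$ ranges over cliques.*

*Proof.* A *wall with label $v$* is a pair $J=(v,gG_{\operatorname{st}(v)})$. The $i$-th letter of a word *crosses* the wall $(v_i,g_1\cdots g_{i-1}G_{\operatorname{st}(v_i)})$. Let $\pi_J(x)\in G_v$ be the ordered product of the letters crossing $J$ in any word for $x$. It is unchanged by the defining relations, so it is well defined, and $\pi_J(xg)=\pi_J(x)\pi_{x^{-1}J}(g)$.

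The letters of a reduced word cross distinct walls [AD, proof of Proposition 3.3]. Writing $\varphi_J=\varphi_v$, we obtain
$$\Phi(x^{-1}y)=\prod_J\varphi_J\big(\pi_J(x)^{-1}\pi_J(y)\big).\tag{3.1}$$

Let $W(x)=\{J:\pi_J(x)\ne e\}$. For $J\in W(x)$, choose a reduced word for $x$ in which the letter crossing $J$ is as far left as possible. The prefix before that letter has no reduced word ending in a letter of $G_{\operatorname{st}(v)}$. It is therefore the unique shortest element $p_J$ of the coset defining $J$.

Put $J'<J$ if $J'\in W(p_J)$. This is a partial order, each $W(x)$ is downward closed, and
$$\pi_{J'}(x)=\pi_{J'}(p_J)\qquad\text{whenever }J'<J\in W(x).\tag{3.2}$$
Incomparable walls of $W(x)$ are crossed in either order by suitable reduced words, so their labels are adjacent. Thus the labels of an antichain in $W(x)$ are distinct and form a clique.

Write the $J$-th factor of (3.1) as $\alpha_J(x)\alpha_J(y)+\langle\xi_J(x),\eta_J(y)\rangle$. Here $\alpha_J=\varphi_J\circ\pi_J$, and the vectors come from admissibility. The second term vanishes unless $J\in W(x)\cap W(y)$.

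Expand the product, and group the terms by the set $T$ of maximal walls at which the second term is chosen. At a wall strictly below a member of $T$, the two choices sum to $\varphi_J(e)=1$, by (3.2). With $\overline T$ the downward closure of $T$, this gives
$$\Phi(x^{-1}y)=\sum_{T\text{ antichain}}\ \prod_{J\in T}\langle\xi_J(x),\eta_J(y)\rangle\prod_{J\notin\overline T}\alpha_J(x)\alpha_J(y).$$
This is a factorization through a direct sum of tensor products. The vector attached to $x$ has squared norm at most
$$C_*\sum_{T\subset W(x)\text{ antichain}}\ \prod_{J\in T}(1-|\alpha_J(x)|^2)\prod_{J\in W(x)\setminus\overline T}|\alpha_J(x)|^2.$$
Form a random subset of $W(x)$ by including each $J$ independently with probability $1-|\alpha_J(x)|^2$. The summand is the probability that its set of maximal elements is $T$. So the sum equals $1$. The same bound holds for $y$. ∎

*Proof of Theorem A.* The lower bound follows from multiplicativity, since a clique generates a direct product. Extension by zero from a subgroup preserves the Herz–Schur norm. For the upper bound we may therefore assume that $\Gamma$ is finite, and also that every $\Lambda(G_v)$ is finite.

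Choose $C_v>\Lambda(G_v)$. Lemmas 3.1 and 3.2 give functions $\Phi\to1$ with $\|\Phi\|\le C_*$, such that each $\Phi1_{\{|g|=d\}}$ is finitely supported.

For $|z|<1$, consider the function on a vertex group equal to $1$ at $e$ and to $z$ elsewhere. The kernel in the definition of admissibility is $(1-z)1_{\{a=b\}}+z(1-z)$ for $a,b\ne e$. So this function is $\frac{|1-z|}{1-|z|}$-admissible. By Lemma 3.2, $\|t^{|g|}\|\le1$ for $0<t<1$, and $\|z^{|g|}\|$ is bounded on each circle $|z|=s<1$.

Cauchy's formula now gives $\|1_{\{|g|=d\}}\|=O_s(s^{-d})$ for every $0<s<1$. Therefore $t^{|g|}\Phi=\sum_dt^d\,\Phi1_{\{|g|=d\}}$ is a norm limit of finitely supported functions, and it has norm at most $C_*$. Letting $t\to1$ and $\Phi\to1$ gives $\Lambda(G)\le C_*$. ∎

## 4. A gluing theorem

Let $\rho$ be a left invariant pseudometric on a group $G$. Put $E_r=\{(x,y):\rho(x,y)\le r\}$ and $B_s=\{x:\rho(e,x)\le s\}$.

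Say that $G$ is *weakly amenable modulo $\rho$* if there is $C_0$ such that, for every finite $F\subset G$, some function of norm at most $C_0$ equals $1$ on $F$ and has $\rho$-bounded support. If the balls of $\rho$ are finite, this is weak amenability.

Let $\mathcal Y$ be a $G$-set indexing pseudometrics $d_Y$ on $G$, with $d_{gY}(gx,gy)=d_Y(x,y)$. Consider the following conditions.

**(G1)** For every $s$ there are $K,M$ such that, for each $x\in B_s$, at most $M$ indices $Y$ satisfy $d_Y(e,x)>K$.

**(G2)** There are $K_0,b$ such that, for every finite $\mathcal H\subset\mathcal Y$, the set $\{x:d_Y(e,x)>K_0\text{ for all }Y\in\mathcal H\}$ has $d_Y$-diameter at most $K_0$ for all but at most $b$ of the $Y\in\mathcal H$.

**(G3)** There is $C\ge1$ such that, for every $r$ and all sufficiently large $R$, there are kernels $k_{R,Y}$ on $E_r$ with $k_{R,gY}(gx,gy)=k_{R,Y}(x,y)$ and the following properties.

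- **(a)** $k_{R,Y}=1$ where $d_Y\le R$, and $k_{R,Y}=0$ where $d_Y>R^+$, for some $R^+\ge R$ independent of $Y$.
- **(b)** $\|k_{R,Y}\|_{E_r}\le C$.
- **(c)** For every $s$, every sufficiently large $K$ and every map $x\mapsto Y(x)$, the kernels $k_{R,Y(x)}(x,y)$ and $k_{R,Y(x)}(y,x)$ have bounded norm, as $R\to\infty$, on
$$\{(x,y)\in E_r\cap B_s^2:\ d_{Y(x)}(e,y)\le K<d_{Y(x)}(e,x)\}.$$

The constant in (b) is independent of $r$. The bound in (c) may depend on everything except $R$.

**Theorem 4.1.** *Suppose that $\rho$ localizes and that (G1) and (G2) hold. Put $\rho'=\max(\rho,\sup_Yd_Y)$.*

1. *If $G$ is weakly amenable modulo $\rho$ and (G3) holds, then $G$ is weakly amenable modulo $\rho'$.*
2. *If the $d_Y$ localize, with constants independent of $Y$, then $\rho'$ localizes.*

*Proof.* Given $s$, take a large $K\ge K_0$ and $M\ge1$ as in (G1). Let $K\le t_1<t_2<\cdots$. Call $x\in B_s$ *bad at $n$* if $t_n<d_Y(e,x)\le t_{n+1}$ for some $Y$, and *good at $n$* otherwise. Each point is bad at no more than $M$ values of $n$.

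Partition the points that are good at $n$ into *classes*, according to the set $\{Y:d_Y(e,x)>t_{n+1}\}$. The triangle inequality and (G2) give the following.

- (α) If $x,y$ lie in different classes, then $d_Y(x,y)>t_{n+1}-t_n$ for some $Y$.
- (β) Each class has $d_Y$-diameter at most $2t_n$ for all but at most $b$ indices $Y$.

*Part 1.* Let $F$ be finite. Choose $\theta$ equal to $1$ on $F$, of norm at most $C_0$, and supported, as a kernel, on some $E_r$. Let $c$ and $s\ge r$ be given by localization, and put $\Omega=E_r\cap B_s^2$. For large $R$ define the invariant kernel
$$\Phi_R=\prod_Yk_{R,Y}\quad\text{on }E_r.$$
By (G1) and (a), only finitely many factors differ from $1$ at each point.

We first show that $\|\Phi_R\|_\Omega\le D$ for some $D$ independent of the large number $R$. Enumerate $W(x)=\{Y:d_Y(e,x)>K\}$ as $Y_1(x),Y_2(x),\dots$. If $R\ge2K$, only the indices in $W(x)\cup W(y)$ contribute to $\Phi_R(x,y)$.

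The sizes of these two sets and the equalities $Y_i(x)=Y_j(y)$ partition $B_s^2$ into finitely many tame pieces, independent of $R$. On each piece, $\Phi_R$ is a product of at most $2M$ factors. A factor whose index lies in both sets is block diagonal, so it has norm at most $C$ by (b). The other factors are bounded by (c). This gives $D$.

Now take $t_1$ large, and define $R_n=2t_n$ and $t_{n+1}=t_n+R_n^+$. Consider $\Phi_{R_n}$ on the points that are good at $n$. By (α), it vanishes between different classes. By (β), within a class it is a product of at most $b$ fixed kernels $k_{R_n,Y}$. So it has norm at most $C^b$ on the good part of $\Omega$.

By Lemma 2.1, for large $L$ the average $\Phi=L^{-1}\sum_{n\le L}\Phi_{R_n}$ satisfies $\|\Phi\|_\Omega\le C^b+1$. The kernel $\theta\Phi$, extended by zero, is invariant. Localization therefore gives
$$\|\theta\Phi\|\le c\,\|\theta\Phi\|_{B_s^2}\le c\,C_0(C^b+1).$$
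This bound is independent of $F$. The support of $\theta\Phi$ is $\rho'$-bounded, and $\theta\Phi=1$ on $F$ if $t_1$ is large enough.

*Part 2.* Let $k$ be supported on $\{\rho'\le r\}$, with $r>0$, and let $s$ be given by localization for $\rho$. After translating $k$, it suffices to bound $N=\|k\|_{B\times B}$ for finite $B\subset B_s$. Note that $N<\infty$.

Take $t_n=K+nr$ and $L=16M$. By (α), on the points that are good at $n$ the kernel $k$ is block diagonal. Within a class, localize successively for the at most $b$ exceptional pseudometrics in (β). For $n\le L$, the resulting sets have $\rho'$-diameter at most some $s'$ depending only on $r$.

Let $N'$ be the supremum of the norms of $k$ on sets of $\rho'$-diameter at most $s'$. Let $c_1\ge1$ be the localization constant of the $d_Y$. Lemma 2.1, with every $k_n=k$, gives $N\le c_1^bN'+N/2$. Hence $N\le2c_1^bN'$. ∎

## 5. Hyperbolic graphs

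Let $Z$ be a connected hyperbolic graph, not necessarily locally finite. Fix an integer $\delta\ge1$ such that geodesics from $o$ to $p$ and to $q$ stay $\delta$-close up to time $(p|q)_o$, the Gromov product. Each side of a geodesic quadrilateral then lies within $2\delta$ of the other three. Distances between sets are infima. We use the following condition.

**(B)** There are $\ell,m$ such that, whenever $d(p,q)=\ell$, there is a set $\Sigma$ of at most $m$ vertices with this property: any vertex of $N(p,2\delta)$ is joined to any vertex of $N(q,2\delta)$ by some geodesic meeting $\Sigma$.

**Lemma 5.1.** *Assume (B), and put $c=\ell+8\delta+2$. Suppose $\operatorname{diam}A\le a$ and $d(p,A)\ge r+a+c$, with $r$ an integer. Then there is a set $\Sigma\subset N(p,r+c)$ of at most $m$ vertices such that*
$$d(A,q)=\min_{w\in\Sigma}\big(d(A,w)+d(w,q)\big)\qquad\text{for all }q\in N(p,r).$$

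*Proof.* On a shortest path from $p$ to $A$, take the vertices $p_1,p_2$ at times $r+2\delta+1$ and $r+2\delta+1+\ell$. By thinness of quadrilaterals, every geodesic from $N(p,r)$ to $A$ passes within $2\delta$ of both. It can therefore be rerouted through the set given by (B) for $p_1,p_2$. The rerouted segment lies in $N(p,r+c)$. ∎

**Proposition 5.2.** *Suppose that $Z$ satisfies (B) and that each relation $d(v,w)\le j$ is tame. Let $(A_x)_{x\in X}$ be nonempty vertex sets of uniformly bounded diameter, such that each relation $d(A_x,w)\le j$ on $X\times Z$ is tame. Then*
$$\limsup_{R\to\infty}\|u_R(d(A_x,A_y))\|\le C_Z,$$
*where $C_Z$ depends on $Z$ but not on the family $(A_x)$.*

*Proof.* Let the integer $a$ bound the diameters. Fix a vertex $o$, and let $\gamma_x$ be a shortest path from $o$ to $A_x$, with length $|x|$ and endpoint $p_x$. Let $\tau(x,y)$ be the largest integer $t\le\min(|x|,|y|)$ such that $d(\gamma_x(i),\gamma_y(i))\le\delta$ for all integers $0\le i\le t$.

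Closeness at time $t$ implies $t\le(p_x|p_y)_o+\delta/2$. Hence $|\tau-(p_x|p_y)_o|\le\delta$, and to decide whether $\tau\ge t$ it suffices to test the times between $t-\delta$ and $t$. So $1_{\{\tau\ge t\}}$ and $1_{\{\tau=t\}}$ have norms bounded in terms of $Z$.

Put $n_t=|x|+|y|-2t$. Then
$$u_R(n_\tau)=u_R(n_0)+\sum_{t\ge1}\big(u_R(n_t)-u_R(n_t+2)\big)1_{\{\tau\ge t\}}.$$
The $t$-th term has norm $O_Z(1/R)$ and is supported where $t\le|x|,|y|\le t+3R$. By (2.1) and (2.3), $\|u_R(n_\tau)\|=O_Z(1)$.

Let $\varepsilon=d(A_x,A_y)-n_\tau$, so that $|\varepsilon|\le2a+2\delta$. It remains to bound $\sum_t\Delta_t$, where
$$\Delta_t=1_{\{\tau=t\}}\big(u_R(n_t+\varepsilon)-u_R(n_t)\big).$$
For large $R$, the kernel $\Delta_t$ vanishes unless $R\le n_t\le4R$. On its support put $p=\gamma_x(t)$ and $q=\gamma_y(t)$. Then $d(p,q)\le\delta$, $d(A_x,p)=|x|-t$ and $d(A_y,q)=|y|-t$. Let $h=a+c+6\delta$, and split $\Delta_t$ into the following parts.

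*The part where $|x|-t\ge h$ and $|y|-t\ge h$.* A geodesic $[p_x,p_y]$ passes within $2\delta$ of $p$. By thinness of quadrilaterals, every geodesic from $A_x$ to $A_y$ meets $N(p,4\delta)\subset N(q,5\delta)$. Apply Lemma 5.1 with $r=5\delta$ to $(p,A_x)$ and to $(q,A_y)$. For fixed $t$, this gives sets $\Sigma_x$ and $\Sigma_y$, depending only on $x$ and on $y$ respectively, such that
$$\varepsilon=\min_{w\in\Sigma_x,\,w'\in\Sigma_y}\Big([d(A_x,w)-d(A_x,p)]+d(w,w')+[d(A_y,w')-d(A_y,q)]\Big).$$
All three summands are integers bounded in terms of $Z$. Thus $\varepsilon$ is bounded and controlled, with constants depending only on $Z$. By (2.4), this part of $\Delta_t$ has norm $O_Z(1/R)$. By (2.1), its sum over $t$ has norm $O_Z(1)$.

*The part where $|x|-t<h$.* Here $A_x\subset N(q,h+a+\delta)$ and $d(q,A_y)\ge R-h$. For large $R$, Lemma 5.1 gives a set $\Sigma_y$, within bounded distance of $q$, such that
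$$d(A_x,A_y)=\min_{w\in\Sigma_y}\big(d(A_x,w)+d(w,A_y)\big).$$
So $\varepsilon$ is again bounded and controlled, uniformly in $t$, though the constants now depend on the family. This part of $\Delta_t$ has norm $O(1/R)$. A given $x$ occurs for at most $h$ values of $t$, and a given $y$ for at most $4R+1$. By (2.1), the sum over $t$ has norm $O(R^{-1/2})$, which tends to $0$.

The part where $|y|-t<h$ is symmetric. ∎

A graph is *uniformly fine* if, for each $n$, the number of circuits of length at most $n$ through an edge is uniformly bounded.

**Lemma 5.3.** *A uniformly fine hyperbolic graph satisfies (B), and each relation $d(v,w)\le j$ is tame.*

*Proof.* We use the fact that an edge occurring exactly once in a closed path lies on a circuit made of edges of that path.

For (B), take $\ell=4\delta+1$, and let $f$ be the middle edge of $[p,q]$. Join $p'\in N(p,2\delta)$ and $q'\in N(q,2\delta)$ to the two ends of $f$ by paths of length at most $4\delta$ inside these disjoint balls. A geodesic $[p',q']$ either contains $f$, or shares an edge with a circuit through $f$ of length at most $16\delta+2$. Let $\Sigma$ consist of the vertices of $f$ and of these circuits.

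For tameness, fix $j$ and a vertex $o$, and choose a geodesic $\gamma_v$ from each $v$ to $o$. Put $n=3j+\delta+1$. Let $\Sigma(v)$ consist of $v$, the vertices of the first $n$ edges of $\gamma_v$, and the vertices of all circuits of length at most $2n+j+\delta$ through those edges. Its size is uniformly bounded.

Suppose $d(v,w)\le j$. Follow $\gamma_v$ and $\gamma_w$ until their distance from $o$ is $\max(0,d(o,v)-2j-\delta-1)$. This takes at most $n$ steps. The endpoints coincide, or are joined by a geodesic of length at most $\delta$ disjoint from $[v,w]$. Consider the resulting closed path. Each edge of $[v,w]$ lies on one of the two initial segments, or on a circuit in this path that uses an edge of one of them.

So each edge of $[v,w]$ has both ends in $\Sigma(v)$ or both ends in $\Sigma(w)$. It follows that $[v,w]$ meets $\Sigma(v)\cap\Sigma(w)$. Hence $d(v,w)\le j$ if and only if some $z\in\Sigma(v)\cap\Sigma(w)$ has $d(v,z)+d(z,w)\le j$. After enumerating the sets $\Sigma(\cdot)$, this is a finite Boolean combination of equalities and conditions on one variable. ∎

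## 6. Relatively hyperbolic groups

*Proof of Theorem B.* Weak amenability passes to subgroups, so assume that all $H_i$ are weakly amenable.

Let $Z$ be the coned-off Cayley graph. It is obtained from a Cayley graph for a finite generating set by adding, for each coset $Y=gH_i$, a vertex $Y$ joined to all elements of that coset. It is hyperbolic and uniformly fine [Bo2, Hr]. Let $\mathcal Y$ be the set of cone vertices, and let $\rho$ be the restriction of the metric of $Z$ to $G$.

The metric $\rho$ has finite asymptotic dimension [Os, Theorem 17], so it localizes. By Lemma 5.3 and Proposition 5.2 applied to singletons, $G$ is weakly amenable modulo $\rho$.

For $a,b\in Y$, let $\angle_Y(a,b)$ be their distance in $Z\setminus\{Y\}$. This metric is finite and equivariant. By uniform fineness, its balls of a given radius have uniformly bounded size. For a vertex $x\ne Y$, put
$$A_Y(x)=\{a\in Y:d(x,a)=d(x,Y)-1\}.$$
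With $\kappa=8\delta+2$, we have the usual angle estimate:

$(*)$ If some geodesic $[x,y]$ avoids $Y$, then $\angle_Y(a,b)\le\kappa$ for all $a\in A_Y(x)$ and $b\in A_Y(y)$.

To see this, follow geodesics from $Y$ through $a$ to $x$ and through $b$ to $y$, for time $\delta+1$ or until they end. If $(x|y)_Y\ge\delta+1$, join the endpoints by a path of length at most $\delta$. Otherwise, join each endpoint to $[x,y]$ by a shortest path, of length at most $\delta$, and travel at most $4\delta+2$ along $[x,y]$. The resulting path from $a$ to $b$ avoids $Y$.

In particular, $A_Y(x)$ has diameter at most $\kappa$, so it is finite. Let $d_Y(x,y)$ be the Hausdorff distance between $A_Y(x)$ and $A_Y(y)$ for the metric $\angle_Y$. We check the hypotheses of Theorem 4.1(1).

**(G1).** If $d_Y(e,x)>\kappa$, then $Y$ lies on every geodesic from $e$ to $x$. For $x\in B_s$ there are at most $s$ such $Y$.

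**(G2).** Take $K_0=2\kappa$ and $b=1$. If $d_Y(e,x)>K_0$ for all $Y\in\mathcal H$, a geodesic from $e$ to $x$ passes through all of $\mathcal H$. The last member $Y_*$ is the one farthest from $e$, so it does not depend on $x$. For the other $Y\in\mathcal H$, $(*)$ puts $A_Y(x)$ within Hausdorff distance $\kappa$ of $A_Y(Y_*)$.

**(G3).** Fix $C>\max_i\Lambda(H_i)$. Choose a finitely supported $\varphi_{i,R}$ on $H_i$, of norm at most $C$, equal to $1$ on the $\angle_{H_i}$-ball of radius $R+\kappa$ about $e$. For $Y=gH_i$, let $k_{R,Y}(x,y)$ be the mean of $\varphi_{i,R}(a^{-1}b)$ over $(a,b)\in A_Y(x)\times A_Y(y)$. Equivariance and (a) are immediate. Averaging the vectors in a factorization gives (b).

For (c), let $K\ge\kappa$ and $Y=Y(x)$. On the set in question, $Y$ lies on a geodesic from $e$ to $x$, so $d(y,Y)\le2s$. Also, $A_Y(y)$ lies in the $K$-neighbourhood of $A_Y(e)$ for $\angle_Y$. This neighbourhood is a set $\{a_1(x),a_2(x),\dots\}$ of bounded size. The set of indices $j$ with $a_j(x)\in A_Y(y)$ is determined by the distances $d(Y(x),y)$ and $d(a_j(x),y)$, which are at most $2s+1$. It is therefore controlled, by Lemma 5.3. Now (2.2) gives (c).

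So $G$ is weakly amenable modulo $\rho'$. If $\rho'(e,g)\le r$, a geodesic from $e$ to $g$ writes $g$ as a product of at most $r$ factors. Each is a generator, an inverse of one, or an element $h\in H_i$ with $\angle_{H_i}(e,h)\le r+\kappa$. Hence the balls of $\rho'$ are finite. ∎

## 7. Mapping class groups

Let $S$ have genus $g$, $n$ punctures and no boundary, with complexity $\operatorname{cx}(S)=3g-3+n\ge1$. Let $G=\operatorname{Mod}(S)$.

It suffices to treat this case. The other surfaces without boundary give finite groups or $\mathrm{SL}_2(\mathbb Z)$, which is the mapping class group of the punctured torus. If there is boundary, gluing on one-holed tori embeds the mapping class group in that of a surface without boundary [FM, §3.6].

### 7.1. Background

We refer to [FM, MM1, MM2]. A *domain* is an isotopy class of essential connected subsurfaces, other than a pair of pants. We include $S$, and we include essential annuli, to which we give complexity $0$. There are finitely many $G$-orbits of domains.

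Write $V\sqsubseteq U$, and call the pair *nested*, if $V$ can be isotoped into $U$. This includes the boundary annuli of $U$. Proper nesting lowers complexity. Write $U\perp V$ if the domains are disjoint and not nested. In the remaining case they *overlap*.

Let $G_U$ be generated by the Dehn twists about all curves in $U$, including its boundary curves. Then $gG_Ug^{-1}=G_{gU}$, and $V\sqsubseteq U$ implies $G_V\le G_U$. If $U\perp V$, then $G_U$ preserves $V$ and commutes with $G_V$. The group $G_S$ has finite index in $G$.

Each domain $Y$ has a hyperbolic curve graph $\mathcal C(Y)$ [MM1]. For $\operatorname{cx}(Y)\ge2$, Bowditch [Bo1, Theorem 1.2] proved that tight geodesics between two distant balls pass through a set of bounded size. This gives (B). For $\operatorname{cx}(Y)=1$, the graph is the Farey graph, which is uniformly fine, so (B) holds by Lemma 5.3. For an annulus, the graph is quasi-isometric to $\mathbb Z$. All these graphs have finite asymptotic dimension [BF].

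Fix a complete marking $\mu$, and let $\pi_Y(x)\subset\mathcal C(Y)$ be the subsurface projection of $x\mu$. These sets are nonempty, equivariant and of uniformly bounded diameter. Let $d_Y(x,y)$ be the Hausdorff distance between $\pi_Y(x)$ and $\pi_Y(y)$, and define $d_Y(x,\partial V)$ similarly. By Lemma 2.2, the $d_Y$ localize with constants independent of $Y$.

We use the following standard facts, in which $\kappa$ depends only on $S$ and $\mu$.

- **(M1)** Distances between projections of curves are bounded in terms of their intersection number. In particular, $\sup_Yd_Y(e,g)<\infty$ for each $g$.
- **(M2)** (Behrstock [Be].) If $Y$ and $V$ overlap, then $\min\{d_Y(x,\partial V),d_V(x,\partial Y)\}\le\kappa$ for all $x$.
- **(M3)** For each $U$, the numbers $d_Y(e,h)$ with $h\in G_U$ and $Y\not\sqsubseteq U$ are bounded.
- **(M4)** $G_U$ acts coboundedly on $\mathcal C(U)$. For the annulus with core $\alpha$ and twist $T_\alpha$, we have $\big|d_\alpha(x,T_\alpha^nx)-|n|\big|\le\kappa$.

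To see (M3), use (M1) if $\partial U$ cuts $Y$, since $h$ fixes $\partial U$. Otherwise $Y$ is disjoint from $U$. Then $h$ acts isometrically on $\mathcal C(Y)$ and preserves the projection of each curve disjoint from $U$. These projections are uniformly coarsely dense.

### 7.2. Product sets

A *product set* is a set with a given expression
$$P=G_{U_1}\cdots G_{U_l}\,g_0,\qquad l\ge0.$$
The $U_i$ are its *letters*. It is a *$\nu$-product set* if all its letters have complexity at most $\nu$. Products and translates of product sets are product sets, with the same complexities of letters.

The *rank* of $P$ is the vector $(n_{\operatorname{cx}(S)},\dots,n_0)$, where $n_j$ counts the letters of complexity $j$. Ranks are well ordered lexicographically.

- **(M5)** Let $U$ be nonannular, let $H$ be $G_U$ or $\operatorname{Stab}(U)$, and let $p,w$ be vertices of $\mathcal C(U)$. Then $\{h\in H:d(p,hw)\le j\}$ is a finite union of product sets. If $H=G_U$, their letters can be taken of complexity less than $\operatorname{cx}(U)$. Also, $\operatorname{Stab}(U)$ is a finite union of product sets.

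Indeed, the stabilizer $H_p$ contains with finite index a product of commuting groups $G_V$. Here $V$ ranges over the annuli about $\partial U\cup p$ and the complementary domains of this multicurve, taking only those in $U$ if $H=G_U$. The same holds for $\operatorname{Stab}(U)$, with the multicurve $\partial U$.

For $j=0$, the set in (M5) is empty or a coset of $H_p$. The group $H$ has finitely many orbits of oriented edges. So for $j>0$ the set is a finite union of sets $H_p\{h\in H:d(p',hw)\le j-1\}$ with $d(p,p')\le1$. Induction on $j$ proves (M5).

By (M4) and (M5), for every $U$ and $N$ there is a set $Q(U,N)$ with
$$\{h\in G_U:d_U(e,h)\le N\}\subset Q(U,N)\subset G_U$$
that is a finite union of product sets whose letters have complexity less than $\operatorname{cx}(U)$. For an annulus it is a finite set.

Let $P_i(N)$ be obtained from $P$ by replacing $G_{U_i}$ with $Q(U_i,N)$. Then **$P_i(N)$ is contained in $P$ and is a finite union of product sets of lower rank.**

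A *shuffle* of the word $U_1\cdots U_l$ is obtained by repeatedly swapping consecutive letters related by $\perp$. The word is *reduced* if no shuffle has two consecutive nested letters. If it is not reduced, deleting the smaller of such a pair does not change the product set.

Let $\prec$ be the partial order on indices generated by the pairs $i<j$ with $U_i\not\perp U_j$. The shuffles are exactly its linear extensions.

Given $z_0\in G$ and $h_i\in G_{U_i}$, put
$$z_i=z_0h_1\cdots h_i,\qquad Y_i=z_{i-1}U_i=z_iU_i.$$
The *length of step $i$* is $d_{Y_i}(z_{i-1},z_i)=d_{U_i}(e,h_i)$.

**Lemma 7.1.** *For each reduced word there is a constant $c$ such that the following hold for all $z_0$ and $h_i$. Call a step long if its length exceeds $2c$.*

1. *Suppose $i\prec j$ and all steps strictly between them for $\prec$ are long. Then for every $o\in G$, either $d_{Y_i}(o,z_i)\le c$ or $d_{Y_j}(o,z_{j-1})\le c$.*
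2. *If all steps other than $j$ are long, then $d_{Y_j}(z_0,z_{j-1})\le c$ and $d_{Y_j}(z_j,z_l)\le c$.*

*Proof.* Shuffling the word, together with the $h_i$, does not change $z_0$, $z_l$ or the domain attached to a step. By (M3), it moves the endpoints of step $i$ by at most a constant $c_0$ in $d_{Y_i}$.

Suppose $j$ covers $i$ in the order $\prec$. In some shuffle these steps are consecutive, with a common endpoint $z$. The letters are not related by $\perp$, and they are not nested because the word is reduced. So $Y_i=zU_i$ and $Y_j=zU_j$ overlap. The numbers $d_{Y_i}(z,\partial Y_j)=d_{U_i}(e,\partial U_j)$ and $d_{Y_j}(z,\partial Y_i)=d_{U_j}(e,\partial U_i)$ depend only on the word. Thus (M2) gives statement 1 for covers, with some $c\ge c_0$.

In general, take a chain of covers from $i$ to $j$. If $d_{Y_i}(o,z_i)>c$, then the next step begins within $c$ of $o$, measured in its own domain. If that step is long, it ends more than $c$ from $o$. Continuing along the chain proves statement 1.

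For statement 2, if $j$ is minimal, shuffling it to the front gives $d_{Y_j}(z_0,z_{j-1})\le c_0$. Otherwise choose a minimal $i\prec j$. Then $d_{Y_i}(z_0,z_i)>2c-c_0\ge c$, and we apply statement 1 with $o=z_0$. The other inequality is symmetric. ∎

**Theorem 7.2.** *For every product set $P$, the relation $x^{-1}y\in P$ on $G\times G$ is tame.*

*Proof.* We induct on the rank. Replacing $y$ by $yg_0^{-1}$, we may assume $g_0=e$. We may also assume that the word is reduced.

If the order $\prec$ is trivial, then $P$ is a subgroup, and the relation is the equality $xP=yP$. Otherwise, choose a minimal index lying strictly below a maximal one, and shuffle them to the two ends. Thus $1\prec l$.

By (M4), there are a constant $c_1$ and maps $f,f':G\to G$ with
$$f(x)\in xG_{U_1},\quad d_{xU_1}(e,f(x))\le c_1,\qquad f'(y)\in yG_{U_l},\quad d_{yU_l}(e,f'(y))\le c_1.$$
Put $N=2c+c_1$. We claim that $x^{-1}y\in P$ if and only if
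$$x^{-1}y\in\bigcup_iP_i(N),\qquad\text{or}\qquad f(x)^{-1}y\in P_1(N),\qquad\text{or}\qquad x^{-1}f'(y)\in P_l(N).$$
These three relations are tame by induction, so the claim proves the theorem.

Each of them implies $x^{-1}y\in P$, because $G_{U_1}P=P=PG_{U_l}$. Conversely, write $y=xh_1\cdots h_l$ and take $z_0=x$. If some step is not long, the first relation holds. Otherwise Lemma 7.1(1), with $o=e$, gives $d_{Y_1}(e,z_1)\le c$ or $d_{Y_l}(e,z_{l-1})\le c$. In the first case $f(x)^{-1}z_1\in Q(U_1,N)$, so the second relation holds. In the second case $z_{l-1}^{-1}f'(y)\in Q(U_l,N)$, so the third holds. ∎

### 7.3. The induction on complexity

For $-1\le\nu\le\operatorname{cx}(S)$, put
$$\rho_\nu(x,y)=\sup\{d_Y(x,y):\operatorname{cx}(Y)>\nu\},$$
with $\rho_{\operatorname{cx}(S)}=0$. By (M1), these are finite left invariant pseudometrics.

**Lemma 7.3.** *Each ball of $\rho_\nu$ is covered by finitely many $\nu$-product sets. In particular, the balls of $\rho_{-1}$ are finite.*

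*Proof.* The group $G$ is a finite union of cosets of $G_S$. So it suffices to cover $P\cap B_r$ for every product set $P$, and we do this by induction on the rank.

We may assume that $P$ is reduced and has a letter $U_j$ of complexity greater than $\nu$. Let $N\ge2c$. If $g\in P$ lies in no $P_i(N)$, then all its steps have length greater than $N$. Lemma 7.1(2) gives
$$d_{Y_j}(e,g)>N-2c-\sup_Yd_Y(e,g_0).$$
Hence $P\cap B_r\subset\bigcup_iP_i(N)$ for large $N$, and induction applies. ∎

We prove by downward induction on $\nu$ that **$\rho_\nu$ localizes and $G$ is weakly amenable modulo $\rho_\nu$.** This is trivial for $\nu=\operatorname{cx}(S)$. For $\nu=-1$ it gives Theorem C.

Fix $\nu\ge0$. We apply Theorem 4.1 with $\rho=\rho_\nu$ and with $\mathcal Y$ the set of domains of complexity $\nu$, so that $\rho'=\rho_{\nu-1}$. It remains to check (G1)–(G3).

The triangle inequality, (M1) and (M3) give the following.

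$(\dagger)$ For each $\nu$-product set there is a constant $K$ with this property. If $y=xh_1\cdots h_lg_0$ and $Y\in\mathcal Y$ satisfies $d_Y(x,y)>K$, then $Y$ is one of the domains $Y_i=xh_1\cdots h_{i-1}U_i$.

Indeed, $Y$ must be nested in some $Y_i$, and $\operatorname{cx}(Y_i)\le\nu$ forces equality.

**(G1)** follows from $(\dagger)$ and Lemma 7.3.

**(G2)** holds with $K_0=2\kappa$ and $b=\operatorname{cx}(S)$. Suppose $Y,V\in\mathcal H$ overlap. By (M2), we may assume $d_V(e,\partial Y)\le\kappa$. Every $x$ in the set considered in (G2) then has $d_V(x,\partial Y)>\kappa$, and hence $d_Y(x,\partial V)\le\kappa$. So that set has $d_Y$-diameter at most $2\kappa$. Thus no two exceptional domains overlap. They have equal complexity, so they are disjoint, and there are at most $\operatorname{cx}(S)$ of them.

We check (G3) separately for $\nu\ge1$ and $\nu=0$. Fix $r$.

### 7.4. Condition (G3) for nonannular domains

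We replace subsurface projections by nearby equivariant sets whose distance relations are tame. Since there are finitely many orbits, we may work with one orbit $G\cdot U\subset\mathcal Y$. Fix $p\in\pi_U(e)$.

**Lemma 7.4.** *There are a finite list $\mathcal P$ of $\nu$-product sets and constants $K_1,a$ with the following properties.*

1. *If $(x,y)\in E_r$, $Y\in G\cdot U$ and $d_Y(x,y)>K_1$, then $Y=xgU$ for some $g\in P\in\mathcal P$.*
2. *If $g\in P\in\mathcal P$ and $d_{gU}(e,g)>a$, then $gU=g'U$ for some $g'$ in a member of $\mathcal P$ of lower rank than $P$.*

*Proof.* Cover $B_r$ as in Lemma 7.3. By $(\dagger)$, statement 1 holds for the list of prefixes $G_{U_1}\cdots G_{U_{i-1}}g_i$ of the covering sets, where $U_i\in G\cdot U$ and $g_i$ is chosen with $g_iU=U_i$.

We show that statement 2 can be ensured for one set $P=G_{U_1}\cdots G_{U_l}g_0$ by adding finitely many $\nu$-product sets of lower rank. Repeating this for the added sets terminates, by König's lemma, because ranks are well ordered.

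Append the letter $U_{l+1}=g_0U$. If the extended word is not reduced, a letter can be deleted without changing $G_{U_1}\cdots G_{U_{l+1}}$. Since $U_{l+1}$ has maximal complexity, we can take this letter among the first $l$. Deleting it from $P$ gives a set $P'$ with $P'U=PU$, and we add $P'$.

If the extended word is reduced, let $c$ be its constant from Lemma 7.1. Add the product sets making up all the $P_i(2c)$. For $g\in P$ outside these, the first $l$ steps are long. Lemma 7.1(2), with $j=l+1$, then gives $d_{gU}(e,g)\le c+d_{g_0U}(e,g_0)$. ∎

Order $\mathcal P$ by nondecreasing rank. Call $Y$ *visible from $x$* if $Y\in xPU$ for some $P\in\mathcal P$. In that case take the first such $P$, and put
$$A_Y(x)=\{xgp:\ g\in P,\ xgU=Y\}\subset\mathcal C(Y).$$
This definition is equivariant. By Lemma 7.4(2) and the choice of $P$, each such $g$ satisfies $d_Y(x,xg)\le a$. So $A_Y(x)$ lies within distance $a$ of $\pi_Y(x)$.

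**Lemma 7.5.** *Visibility is a tame relation between $x$ and $Y$. For each $j$, the relation "$Y$ is visible from $x$ and $d(A_Y(x),w)\le j$", between $x$ and pairs $(Y,w)$ with $w\in\mathcal C(Y)$, is tame. So is the relation $d(v,w)\le j$ on $\mathcal C(U)$.*

*Proof.* Write each pair as $(Y,w)=z(U,w_0)$, with $z\in G$ and $w_0$ in a fixed finite set of vertices. We have $Y\in xPU$ if and only if $x^{-1}z\in P\operatorname{Stab}(U)$. Some $g\in P$ satisfies $xgU=Y$ and $d(xgp,w)\le j$ if and only if
$$x^{-1}z\in P\cdot\{h\in\operatorname{Stab}(U):d(p,hw_0)\le j\}.$$
These conditions are tame by (M5) and Theorem 7.2. The first two relations in the lemma are Boolean combinations of them.

For the third, write $v=hv_0$ and $w=h'w_0$, with $h,h'\in\operatorname{Stab}(U)$ and $v_0,w_0$ in the finite set. Then apply (M5) and Theorem 7.2 to $h^{-1}h'$. ∎

Define
$$k_{R,Y}(x,y)=\begin{cases}u_R\big(d(A_Y(x),A_Y(y))\big)&\text{if $Y$ is visible from both $x$ and $y$,}\\ 1&\text{otherwise.}\end{cases}$$
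By Lemma 7.4(1), condition (a) holds for large $R$, with $R^+=4R$.

By Lemma 7.5 and Proposition 5.2, $\|k_{R,U}\|\le C_{\mathcal C(U)}+3$ for large $R$. This constant does not depend on $r$. Equivariance gives (b).

For (c), put $Y=Y(x)$. The kernel is symmetric, so one order of the variables suffices. Visibility is tame, so we may restrict to pairs for which $Y$ is visible from both points.

Choose $p_Y\in\pi_Y(e)$. Since $d_Y(e,y)\le K$, the set $A_Y(y)$ lies in a ball $N(p_Y,r_1)$ of fixed radius. If $A_Y(x)$ is too close to $p_Y$ for Lemma 5.1 to apply, the kernel equals $1$ for large $R$. This is a condition on $x$ alone. Otherwise Lemma 5.1 gives at most $m$ vertices $w_i(x)\in N(p_Y,r_1+c)$ such that
$$d(A_Y(x),A_Y(y))=\min_i\big(d(A_Y(x),w_i(x))+d(w_i(x),A_Y(y))\big).$$
The first summands depend only on $x$. The second summands are at most $2r_1+c$, so they are controlled by Lemma 7.5. Now (2.2) gives (c).

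### 7.5. Condition (G3) for annuli

Let $\nu=0$, and identify annuli with their core curves. Take a finite list $\mathcal P$ of $0$-product sets that covers $B_r$ and is closed under deleting letters. Order it by nondecreasing number of letters.

For $(x,y)\in E_r$ and a curve $\alpha$, let $P$ be the first member of $\mathcal P$ that contains $x^{-1}T_\alpha^ny$ for some $n\in\mathbb Z$. Such a member exists, since $x^{-1}y\in B_r$. Put
$$I_\alpha(x,y)=\{n:x^{-1}T_\alpha^ny\in P\}.$$

We claim that $d_\alpha(x,T_\alpha^ny)$ is uniformly bounded for $n\in I_\alpha(x,y)$. Write $T_\alpha^ny=xh_1\cdots h_lg_0$. If the distance exceeded the constant in $(\dagger)$, then $\alpha$ would be the core of some $Y_i$. Then $z_{i-1}h_iz_{i-1}^{-1}=T_\alpha^q$ for some $q$, and
$$x^{-1}T_\alpha^{n-q}y=h_1\cdots h_{i-1}h_{i+1}\cdots h_lg_0$$
would lie in an earlier member of $\mathcal P$. This proves the claim.

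By (M4), choose integers $t_\alpha(x)$ such that $d_\alpha(x,T_\alpha^{t_\alpha(x)})$ is uniformly bounded. The claim and (M4) give a constant $J$ with
$$I_\alpha(x,y)\subset t_\alpha(x)-t_\alpha(y)+[-J,J].\tag{7.1}$$
Define
$$D_\alpha(x,y)=\min I_\alpha(x,y),\qquad k_{R,\alpha}(x,y)=u_R(D_\alpha(x,y)).$$
These kernels are equivariant, because $T_{g\alpha}=gT_\alpha g^{-1}$. By the claim and (M4), $|D_\alpha|$ differs from $d_\alpha$ by a uniformly bounded amount. So (a) holds for large $R$, with $R^+=4R$.

For (b), fix $\alpha$. By (7.1), the bounded integer $D_\alpha(x,y)-t_\alpha(x)+t_\alpha(y)$ is determined on $E_r$ by the truth values of the relations
$$\big(T_\alpha^{-t_\alpha(x)-j}x\big)^{-1}\big(T_\alpha^{-t_\alpha(y)}y\big)\in P\qquad(P\in\mathcal P,\ |j|\le J).$$
Namely, one takes the first $P$ for which some $j$ works, and then the least such $j$. These relations are pullbacks of the tame relations in Theorem 7.2, so their norms are bounded independently of $\alpha$. By (2.3) and (2.4),
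$$\|k_{R,\alpha}\|_{E_r}\le C_u+O(1/R).$$
Thus (b) holds with $C=C_u+1$, which is independent of $r$.

For (c), let $\alpha=\alpha(x)$ and $d_\alpha(e,y)\le K$. Then $t_\alpha(y)$ is bounded, by (M4). Put $x_j=T_\alpha^{-t_\alpha(x)-j}x$, which is a function of $x$ alone. By (7.1), there is $J'$ such that $D_\alpha(x,y)-t_\alpha(x)$ is determined by the relations $x_j^{-1}y\in P$, and $D_\alpha(y,x)+t_\alpha(x)$ by the relations $y^{-1}x_j\in P$, for $P\in\mathcal P$ and $|j|\le J'$. Both functions are controlled, by Theorem 7.2. So (2.2) gives (c).

This verifies (G3) for every $\nu\ge0$. Theorem 4.1 completes the induction of §7.3, and Theorem C is proved. ∎
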